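\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cube}{\{\pm1\}}
\newcommand{\SDN}{\mathrm{SDN}}
\newcommand{\VSTAT}{\mathrm{VSTAT}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dist}{\mathrm{dist}}

\title{Quiet Planting for $k$-SAT,\\ the Optimal Number of Solutions of Arbitrary Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A planted $k$-SAT distribution is quiet if it is hard to tell apart from the uniform one. Ahmadi, Banihashem, Gholami, Hajiaghayi and Olkowski recently used linear codes to plant many solutions of prescribed geometry while staying quiet, for statistical queries, up to about $n^{r/2}$ clauses. For $r=\delta k$ they plant $2^{(1-H(\delta))k}$ solutions when $\delta<1/2$. No code gives more than a constant number of solutions when $\delta>1/2$.

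This work determines the optimal trade-off. For every fixed $\delta\in(0,1)$, the largest number of solutions of arbitrary geometry that can be planted with $r\ge\delta k$ is $2^{R(\delta)k\pm O(k^{1/3})}$, where $R(\delta)=H\big(\frac12-\frac12\sqrt{\delta(2-\delta)}\big)$. The upper bound holds for every planting method. For $2\le L\le k$ solutions, the optimum is $r=k-\Theta(\sqrt L)$. Our main tool is a sharp $L_1$ uncertainty principle on the Boolean cube. Its proof also gives $\|p\|_2\le 3^{d/2}\|p\|_1$ for every polynomial $p$ of degree $d$, which determines the optimal base in a question of Lifshitz.
\end{abstract}

\noindent\textbf{Keywords:} Satisfiability, Quiet Planting, Statistical Query, Uncertainty Principle

\section{Introduction}

A random $k$-SAT formula on $n$ variables with many clauses is almost never satisfiable. To obtain satisfiable formulas, as benchmarks for solvers or as a source of average-case hardness, one fixes an assignment and draws only clauses that it satisfies. The planting is called \emph{quiet} when efficient algorithms cannot distinguish the result from a uniformly random formula.

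A standard form of evidence for quietness is a lower bound in the statistical query (SQ) model of Kearns~\cite{Kearns}. Feldman, Perkins and Vempala~\cite{FPV} (STOC'15) showed that a planted solution is hidden from SQ algorithms up to roughly $n^{r/2}$ clauses when the signs within a clause are $(r-1)$-wise uniform. We call $r$ the \emph{exponent} of the planting. A single solution can be planted with exponent $k$.

Ahmadi et al.~\cite{ABGHO} extended this theory to several solutions whose pairwise XORs are prescribed. Their main theorem states that if a $[k,t,r]$ binary linear code exists, then any $L<2^t$ assignments can be planted, up to a common XOR-rotation, with exponent $r$. The construction inherits the limits of codes. Two solutions already force $r\le 2k/3$, since the three nonzero words of a two-dimensional code have total weight at most $2k$. By the Plotkin bound, exponentially many solutions force $r<k/2$. This leaves open how many solutions can be planted with a given exponent.

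\paragraph{Our Contributions.}
We answer this question in the model of~\cite{ABGHO}. First, we show that $2^{R(\delta)k-O(k^{1/3})}$ solutions of any geometry can be planted with exponent at least $\delta k$. The rate $R(\delta)$ is positive for all $\delta<1$, so any subexponential number of solutions can be planted with exponent $(1-o(1))k$. Second, we show that no planting method does better, whether or not it is built from $(r-1)$-wise uniform distributions.

The first result rests on a new inequality. If $p$ is a polynomial of degree $\delta k$ on $\cube^k$, then a set with substantially fewer than $2^{R(\delta)k}$ points carries only a small part of $\sum_x|p(x)|$. By duality, every such set is avoided by a $\delta k$-wise uniform distribution. We use these distributions in place of codes.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notations.}
We write bits as $\pm1$, so XOR is the coordinate-wise product. For $S\subseteq[k]$, let $\chi_S(x)=\prod_{i\in S}x_i$, and let $\chi=\chi_{[k]}$. Every real function on $\cube^k$ has an expansion $p=\sum_S\hat p(S)\chi_S$. Its degree is the largest $|S|$ with $\hat p(S)\neq0$. Expectations and norms $\|p\|_b$ refer to the uniform measure unless stated otherwise. The number of $-1$ entries of $x$ is $\wt(x)$. We put $h(t)=-t\ln t-(1-t)\ln(1-t)$, $H=h/\ln2$, and
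\[
R(\delta)=H\Big(\frac{1-\sqrt{\delta(2-\delta)}}{2}\Big),\qquad
W=W(k,\delta)=\Big(\frac{\delta k}{1-\delta}\Big)^{1/3}.
\]
The function $R$ is a decreasing bijection of $[0,1]$.

\paragraph{SAT Notation.}
A clause is a pair $(I,x)$, where $I$ is a sequence of $k$ distinct variables from $[n]$ and $x\in\cube^k$ is a sign pattern. An assignment $\sigma\in\cube^n$ satisfies it unless $x=-\sigma[I]$. The uniform distribution on clauses is $\cU$. For a clause distribution $\cQ$ and $\tau\in\cube^n$, the rotation $\cQ_\tau$ is the law of $(I,x\,\tau[I])$ for $(I,x)\sim\cQ$.

A family $\cD$ of clause distributions \emph{plants} $\cA\subseteq\cube^n$ if for every $\cQ\in\cD$ there is a $\tau$ such that, with probability one, a clause from $\cQ$ is satisfied by $\sigma\tau$ for all $\sigma\in\cA$. This is the requirement imposed in~\cite{ABGHO}.

\paragraph{Uniformness.}
A distribution $Q$ on $\cube^k$ is \emph{$d$-wise uniform} if $\E_Q\chi_S=0$ whenever $1\le|S|\le d$. A clause distribution is $d$-wise uniform if $I$ is uniform and, for each $I$, the conditional law $Q_I$ of $x$ is $d$-wise uniform. For a nonempty proper subset $B$ of the cube, let $r(B)$ be the largest $r$ such that some $(r-1)$-wise uniform distribution gives $B$ probability zero. Then $1\le r(B)\le k$. We define
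\[
r(k,L)=\min\{r(B):1\le|B|\le L\}.
\]

\paragraph{Statistical Dimension.}
The problem $\cB(\cD,\cU)$ is to decide whether an unknown distribution is $\cU$ or belongs to $\cD$. The oracle $\VSTAT(t)$ takes a $[0,1]$-valued function of a clause and returns its mean $\mu$ up to an error of $\max\{1/t,\sqrt{\mu(1-\mu)/t}\}$. For a finite family $\cD'$, let
\[
\kappa_2(\cD',\cU)=\max_{f:\ \E_\cU f^2=1}\ \E_{\cQ\sim\cD'}\big|\E_\cQ f-\E_\cU f\big| .
\]
We write $\SDN(\cB(\cD,\cU),\kappa)\ge q$ if there is a finite nonempty $\cD_0\subseteq\cD$ such that $\kappa_2(\cD',\cU)\le\kappa$ for all $\cD'\subseteq\cD_0$ with $|\cD'|\ge|\cD_0|/q$. By~\cite[Theorem 3.4]{FPV}, solving $\cB(\cD,\cU)$ with probability $2/3$ then takes $\Omega(q)$ queries to $\VSTAT(\Omega(\kappa^{-2}))$.

\section{Quiet planting of the optimal number of solutions}

Our main result identifies $r(k,L)$ as the best possible exponent and estimates it. The proof is assembled in Appendix~\ref{app:main}.

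\begin{theorem}\label{thm:main}
Let $2\le L\le2^{k-1}$ and $n\ge k$. Define $\delta\in(0,1)$ by $L=2^{R(\delta)k}$, and let $r=r(k,L)$. Then
\begin{equation}\label{eq:main}
\delta k-2W<r\le\delta k+16W .
\end{equation}
If $L\le k$, then $k-r=\Theta(\sqrt L)$, with absolute constants. Moreover:
\begin{enumerate}
\item Every set $\cA$ of at most $L$ assignments is planted by a family $\cD$ such that, for all integers $q\ge2$,
\begin{equation}\label{eq:sdn}
\SDN\Big(\cB(\cD,\cU),\ 2^{k+1}\Big(\frac{k\log_2q}{n}\Big)^{r/2}\Big)\ge q .
\end{equation}
\item There is a set $\cA$ of at most $L$ assignments such that every finite nonempty family $\cD'$ that plants $\cA$ has $\kappa_2(\cD',\cU)\ge c_kn^{-r/2}$, where $c_k>0$ depends only on $k$.
\end{enumerate}
\end{theorem}

The first item is the conclusion of the main theorem of~\cite{ABGHO}, with $r(k,L)$ in place of the distance of a code. The second item shows that a bound of the form~\eqref{eq:sdn} with any larger exponent fails for large $n$, already at $q=2$.

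For fixed $\delta$ we have $W=O(k^{1/3})$, and $R$ is smooth on $(0,1)$. Hence the largest $L$ with $r(k,L)\ge\delta k$ is $2^{R(\delta)k\pm O(k^{1/3})}$. The following table compares the limiting rates $\frac1k\log_2L$. Its third row is what an argument of Austrin and H\aa stad~\cite{AH} gives with the constant from~\cite{IX} (see Section~\ref{sec:related}).

\begin{center}
\begin{tabular}{lcccc}
\hline
$\delta=r/k$ & $0.10$ & $0.25$ & $0.50$ & $0.75$\\
\hline
Ahmadi et al., with Gilbert--Varshamov codes & $0.531$ & $0.189$ & $0$ & $0$\\
Hamming and Plotkin limits on all codes & $0.714$ & $0.456$ & $0$ & $0$\\
Earlier moment comparison & $0.746$ & $0.366$ & $0$ & $0$\\
Theorem~\ref{thm:main} (optimal) & $0.858$ & $0.656$ & $0.355$ & $0.118$\\
\hline
\end{tabular}
\end{center}

As in~\cite{FPV,ABGHO}, the hardness statement concerns SQ algorithms, with $k$ fixed and $n$ large. Our sampler solves a linear program with $2^k$ variables for each clause. It is therefore slower than the code-based sampler when $L$ is much smaller than $2^k$.

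\section{Statistical lower bound for $(r-1)$-wise uniform distributions}

The step from uniformness to hardness is due to Ahmadi et al.~\cite{ABGHO}, who generalized~\cite{FPV}. We include a short proof with explicit constants in Appendix~\ref{app:sq}.

\begin{theorem}[\cite{FPV,ABGHO}]\label{thm:sq}
If $\cQ$ is an $(r-1)$-wise uniform clause distribution, then $\cD=\{\cQ_\tau:\tau\in\cube^n\}$ satisfies~\eqref{eq:sdn} for all integers $q\ge2$.
\end{theorem}

\section{Construction of $(r-1)$-wise uniform distributions}

Fix the variable sequence $I$. All assignments in $\cA$ satisfy $(I,x)$ exactly when $x$ lies outside $B_I=\{-\sigma[I]:\sigma\in\cA\}$, a set of at most $L$ points. Thus we need a highly uniform distribution that avoids a given small set. The obstruction would be a low-degree polynomial of mean zero that is positive outside the set. Such a polynomial has at least half of its $L_1$ mass on the set. The next theorem, our main technical result, rules this out.

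\begin{theorem}[$L_1$ uncertainty principle]\label{thm:unc}
Let $\delta\in(0,1)$, and let $B\subseteq\cube^k$ have at most $2^{R(\delta)k}$ points. Every polynomial $p$ of degree at most $d$, where $0\le d\le\delta k$, satisfies
\[
\sum_{x\in B}|p(x)|\le\exp\Big(-\frac14\Big(\frac{\delta k-d}{W}\Big)^{3/2}\Big)\sum_{x}|p(x)| .
\]
\end{theorem}

We first describe the idea. Fourier analysis does not interact well with $|p|$, so we treat $|p|$ as a measure and work in $L_2(|p|)$. In this space the sign of $\chi p$ is orthogonal to all polynomials of degree below $k-d$. We change the norm by weighting degree $j$ with $e^{sj}$. Multiplication by a coordinate then becomes an involution of norm at most $e^s$. This construction adapts an idea of Belovs~\cite{Belovs} from quantum query complexity.

It remains to bound the norm of multiplication by a function supported on $B$. We split $B$ one coordinate at a time. A split in proportions $t$ and $1-t$ costs a factor of about $\exp(2s\sqrt{t(1-t)})$ and uses up entropy $h(t)$. The total entropy is at most $\ln|B|$, and concavity gives the rate $R$.

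Duality turns Theorem~\ref{thm:unc} into the distributions that we need.

\begin{theorem}\label{thm:cons}
Let $\delta\in(0,1)$ and $\eta\in(0,1]$, and let $d$ be an integer with $0\le d\le\delta k-(4\ln(1+1/\eta))^{2/3}W$. For every $B\subseteq\cube^k$ with $|B|\le2^{R(\delta)k}$, there is a $d$-wise uniform distribution $Q$ such that
\begin{enumerate}
\item[(i)] $Q(x)=0$ for $x\in B$, and
\item[(ii)] $|2^kQ(x)-1|\le\eta$ for $x\notin B$.
\end{enumerate}
For $\eta=1$ it suffices that $0\le d\le\delta k-2W$.
\end{theorem}

The distributions of~\cite{ABGHO} are supported on affine subspaces over $\mathbb F_2$, which exposes them to Gaussian elimination. For $\eta<1$ and $|B|<2^{k-1}$, ours are supported on more than half of the cube, so they satisfy no nontrivial affine equation. For constant $\eta$ this costs only $O(W)$ in the exponent.

The same method gives a dimension-free inequality.

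\begin{theorem}\label{thm:moment}
Every real polynomial $p$ of degree at most $d$ on $\cube^k$ satisfies $\|p\|_b\le(2b-1)^{d/2}\|p\|_1$ for all $b\ge1$.
\end{theorem}

Lifshitz asked for the least $C_*$ such that $\|p\|_2\le C_*^d\|p\|_1$ always holds. Ivanisvili and Xie~\cite{IX} show that $\sqrt3\le C_*\le2.408\ldots$. Theorem~\ref{thm:moment} gives $C_*=\sqrt3$. The three theorems of this section are proved in Appendix~\ref{app:cons}.

\section{Worst-case geometries}

Lastly, we show that the construction cannot be improved. A Hamming ball is an almost extremal obstacle. This is essentially Tiet\"av\"ainen's covering radius bound~\cite{Tiet}, which we reprove in the form that we need.

\begin{theorem}\label{thm:ball}
With the notation of Theorem~\ref{thm:main}, $r(k,L)\le\delta k+16W$.
\end{theorem}

Any obstacle $B$ can be turned into a geometry that defeats every planting method. We split the variables into $k$ blocks and let each block copy one coordinate of $B$.

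\begin{theorem}\label{thm:converse}
Let $B$ be a nonempty proper subset of $\cube^k$, let $r=r(B)$, and let $n\ge k$. There is a set $\cA$ of $|B|$ assignments such that every finite nonempty family $\cD'$ that plants $\cA$ has $\kappa_2(\cD',\cU)\ge c_kn^{-r/2}$. Moreover, for every family $\cD$ that plants $\cA$, a randomized algorithm solves $\cB(\cD,\cU)$ with probability at least $2/3$ using six queries to $\VSTAT(C_kn^r)$. The positive constants $c_k,C_k$ depend only on $k$.
\end{theorem}

Both proofs are in Appendix~\ref{app:worst}.

\section{Related work}\label{sec:related}

The model, Theorem~\ref{thm:sq}, and the idea of letting the sign distribution depend on the variables of the clause come from Ahmadi et al.~\cite{ABGHO}. They also formulate the choice of $Q_I$ as a linear program, and solve it with codes. We determine when that program is feasible in the worst case. The polynomial certificate in Theorem~\ref{thm:converse} is of the kind used for refutation by Allen, O'Donnell and Witmer~\cite{AOW}.

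Austrin and H\aa stad~\cite{AH} showed that every subset of the cube of density $1-2^{-O(d)}$ supports a $d$-wise uniform distribution. Quantitatively, a nonzero polynomial $p$ of mean zero is negative with probability at least $\|p\|_1^2/(4\|p\|_2^2)$. This gives the rate $1-2\delta\log_2C_*$. Hypercontractivity gives $C_*\le e$~\cite[Theorem 9.22]{OD}, which was improved in~\cite{EI,IX}. Even the optimal value $C_*=\sqrt3$ does not yield $R(\delta)$ by this route. For Hamming balls and $d\le k^{1/3}/\log^2k$, Bazzi~\cite{Bazzi} showed that Tiet\"av\"ainen's bound on the deviation from $k/2$ is tight up to a factor of two.

The sharp $L_2$ uncertainty principle on the cube is due to Polyanskiy and Samorodnitsky~\cite{PS}, whose discussion also mentions an $L_1$ variant. Weinberger~\cite{Wein} recently refined the $L_2$ principle with a cube-root remainder, balancing a linear against a cubic term as we do. For degree $\delta k$, the $L_2$ threshold is $R(2\delta)$, the first linear programming bound of coding theory. In $L_1$ terms, these results cover polynomials that are squares. Theorem~\ref{thm:unc} covers all polynomials, and to our knowledge it is new. The concavity in Lemma~\ref{lem:entropy} also underlies Samorodnitsky's logarithmic Sobolev inequality~\cite{Sam}.

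Our proof borrows from quantum query complexity. Belovs~\cite{Belovs} filters the $L_2$ space of a dual polynomial by degree to obtain an adversary matrix. Exponential weights on such filtrations appear in the multiplicative adversary method~\cite{Spalek,MR}. The quantum query complexity of identifying one of $L$ known strings of length $k$ is known up to constant factors (see Kothari~\cite{Kothari} and the work cited there). Through the polynomial method, those algorithms can be used to bound $k-r(k,L)$ up to an unspecified constant factor, which does not determine the rate. Our statement for $L\le k$ is the analogue of the $\Theta(\sqrt L)$ bound for that problem, and uses the same reduction to $L$ coordinates.

\appendix

\section{Preliminaries -- Entropy}

Let $v(t)=2\sqrt{t(1-t)}$. For $\delta\in(0,1)$, put $\rho=\frac12\big(1-\sqrt{\delta(2-\delta)}\big)$. Then $v(\rho)=1-\delta$ and $2^{R(\delta)k}=e^{h(\rho)k}$.

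\begin{lemma}\label{lem:entropy}
We have $\ln2-h(\rho)\le\delta$. There are $\gamma\ge1$ and $a\ge(1-\delta)/7$ such that $v(t)\le a+\gamma h(t)$ for all $t\in[0,1]$, with equality at $t=\rho$.
\end{lemma}

\begin{proof}
By symmetry and continuity, it suffices to consider $t=1/(1+e^{2\omega})$ with $\omega>0$. Then $v=1/\cosh\omega$ and $dh/d\omega=-\omega/\cosh^2\omega$, so $dv/dh=\sinh\omega/\omega$. This derivative is at least $1$, and it decreases as $h$ increases. Integrating from $h(\rho)$ to $\ln2$ gives the first claim. Also, $v$ is a concave function of $h$, and we let $a+\gamma h$ be its tangent at $h(\rho)$.

To bound $a$, take the $\omega$ that corresponds to $\rho$, and put $\xi=e^{-2\omega}\in(0,1)$. Then $h(\rho)=\ln(1+\xi)+\frac{\xi}{1+\xi}\ln\frac1\xi$, and
\[
\frac{\gamma h(\rho)}{v(\rho)}=\frac{\sinh2\omega}{2\omega}\,h(\rho)
=\frac{(1+\xi)\ln(1+\xi)}{2\xi}\cdot\frac{1-\xi}{\ln(1/\xi)}+\frac{1-\xi}{2}.
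\]
The first factor is at most $\ln2$, by convexity of $(1+\xi)\ln(1+\xi)$ on $[0,1]$. The second factor is the logarithmic mean of $1$ and $\xi$, so it is at most $(1+\xi)/2$. The whole expression is therefore at most $(1+\ln2)/2<6/7$. Hence $a=v(\rho)-\gamma h(\rho)\ge v(\rho)/7$.
\end{proof}

\section{Construction of $(r-1)$-wise uniform distributions -- Proof of Theorems~\ref{thm:unc}, \ref{thm:cons} and~\ref{thm:moment}}\label{app:cons}

An involution is a linear operator whose square is the identity. For commuting involutions $Z_1,\dots,Z_j$ and $g:\cube^j\to\mathbb R$, define
\[
g(Z)=\sum_{S\subseteq[j]}\hat g(S)\prod_{i\in S}Z_i .
\]

\subsection{Reduction to commuting involutions}

\begin{lemma}\label{lem:inv}
Let $p\ne0$ have degree at most $d\le k$, and let $s>0$. There are commuting involutions $Z_1,\dots,Z_k$ on a finite-dimensional real inner product space such that $\|Z_i\|_\op\le e^s$ for all $i$ and, for every $g:\cube^k\to\mathbb R$,
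\[
\Big|\sum_xg(x)\chi(x)p(x)\Big|\le e^{-s(k-d)}\,\|g(Z)\|_\op\sum_x|p(x)| .
\]
\end{lemma}

\begin{proof}
Let $\nu(x)=|p(x)|/\sum_y|p(y)|$. Consider the real functions on the support of $p$, with the inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$ of $L_2(\nu)$. Let $\cP_j$ be the subspace of restrictions of polynomials of degree at most $j$, with $\cP_{-1}=\{0\}$. Note that $\cP_k$ is the whole space.

Write $f=\sum_{j=0}^kf_j$, where $f_j\in\cP_j$ is orthogonal to $\cP_{j-1}$. Define a second inner product norm by
\begin{equation}\label{eq:star}
\|f\|_*^2=\sum_{j=0}^ke^{2sj}\|f_j\|^2
=\|f\|^2+\sum_{j\ge0}\big(e^{2s(j+1)}-e^{2sj}\big)\dist(f,\cP_j)^2 ,
\end{equation}
where distances are measured in $\|\cdot\|$. The two expressions agree because $\dist(f,\cP_j)^2=\sum_{i>j}\|f_i\|^2$. Operator norms will refer to $\|\cdot\|_*$.

Let $Z_i$ be multiplication by $x_i$. These operators are commuting involutions, and $g(Z)$ is multiplication by $g$. Each $Z_i$ preserves $\|\cdot\|$ and maps $\cP_{j-1}$ into $\cP_j$. Therefore $\dist(Z_if,\cP_j)\le\dist(f,\cP_{j-1})$ for $j\ge0$. Substituting in~\eqref{eq:star} and shifting the index gives
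\[
\|Z_if\|_*^2\le e^{2s}\|f\|^2+e^{2s}\sum_{j\ge0}\big(e^{2s(j+1)}-e^{2sj}\big)\dist(f,\cP_j)^2=e^{2s}\|f\|_*^2 .
\]

Let $\phi=\operatorname{sign}(\chi p)$. Then $\|\phi\|=1$ and $\langle g,\phi\rangle=\sum_xg\chi p\big/\sum_x|p|$. If $f$ has degree less than $k-d$, then $fp$ has degree less than $k$, so $\sum_xf\chi p=0$. Thus $\phi$ is orthogonal to $\cP_{k-d-1}$, and
\[
|\langle g,\phi\rangle|\le\dist(g,\cP_{k-d-1})\le e^{-s(k-d)}\|g\|_* .
\]
Finally, $g=g(Z)\mathbf 1$ and $\|\mathbf 1\|_*=1$, so $\|g\|_*\le\|g(Z)\|_\op$.
\end{proof}

\subsection{Splitting one coordinate}

Fix $s>0$, and put $\beta=\tanh s$ and $N_{\pm}(y,y')=y^2+y'^2\pm2\beta yy'$. For $\alpha_+,\alpha_-\ge0$, define
\[
F(\alpha_+,\alpha_-)=\max_{\substack{w_+,w_-\ge0\\ w_++w_-=1}}
\sqrt{\frac{N_+(\alpha_+w_+,\alpha_-w_-)}{N_-(w_+,w_-)}} .
\]
Since $\beta<1$, the denominator is positive. The function $F$ is continuous, symmetric, and homogeneous of degree one.

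\begin{lemma}\label{lem:split}
Let $Z_1,\dots,Z_j$ be commuting involutions of norm at most $e^s$ on a real inner product space. Let $g:\cube^j\to\mathbb R$, and let $g_\pm$ be its restrictions to $x_j=\pm1$. If $\|g_\pm(Z)\|_\op\le\alpha_\pm$, then $\|g(Z)\|_\op\le F(\alpha_+,\alpha_-)$.
\end{lemma}

\begin{proof}
Let $E_\pm$ be the eigenspaces of $Z_j$ for $\pm1$. If $e_\pm\in E_\pm$ are unit vectors, then $Z_j$ exchanges $e_++e_-$ and $e_+-e_-$. So the ratio $(1+\langle e_+,e_-\rangle)/(1-\langle e_+,e_-\rangle)$ of their squared norms lies in $[e^{-2s},e^{2s}]$. Equivalently, $|\langle e_+,e_-\rangle|\le\beta$.

Write any vector as $f=f_++f_-$ with $f_\pm\in E_\pm$, and let $w_\pm=\|f_\pm\|$. Then $\|f\|^2\ge N_-(w_+,w_-)$. Also $g(Z)f=g_+(Z)f_++g_-(Z)f_-$. The two summands lie in $E_+$ and $E_-$, because $g_\pm(Z)$ commutes with $Z_j$. Their norms are at most $\alpha_\pm w_\pm$. Hence $\|g(Z)f\|^2\le N_+(\alpha_+w_+,\alpha_-w_-)$.
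\end{proof}

The next lemma bounds $F$ in a form that can be compared with entropy.

\begin{lemma}\label{lem:F}
For all $\alpha_+,\alpha_->0$ there is a $t\in(0,1)$ such that
\[
\ln F(\alpha_+,\alpha_-)\le t\ln\alpha_++(1-t)\ln\alpha_-+\psi(t),
\qquad
\psi(t)=\int_0^s\sqrt{v(t)^2+(1-2t)^2\tanh^2\sigma}\;d\sigma .
\]
\end{lemma}

\begin{proof}
By homogeneity and symmetry, assume that $\alpha_\pm=e^{\pm y}$ with $y\ge0$. Define $z>y$ by $\cosh z=\cosh y\cosh s$. The quadratic form $e^{2z}N_-(w_+,w_-)-N_+(e^yw_+,e^{-y}w_-)$ has positive diagonal entries $e^{2z}-e^{\pm2y}$ and off-diagonal entry $-\beta(e^{2z}+1)$. Its determinant is
\[
4e^{2z}\big(\cosh^2z-\cosh^2y-\beta^2\cosh^2z\big)=0 .
\]
So the form is positive semidefinite, and $\ln F\le z$.

Choose $u\in[0,1)$ such that $\sinh y=(u/\bar u)\tanh s$, where $\bar u=\sqrt{1-u^2}$. For $\sigma\in[0,s]$, define $y(\sigma)$ and $z(\sigma)$ by
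\[
\sinh y(\sigma)=\frac u{\bar u}\tanh\sigma,\qquad \sinh z(\sigma)=\frac{\sinh\sigma}{\bar u}.
\]
Squaring shows that $\cosh z(\sigma)=\cosh y(\sigma)\cosh\sigma$. Thus $(y(\sigma),z(\sigma))$ runs from $(0,0)$ to $(y,z)$. Let $G(\sigma)=\bar u\cosh y(\sigma)=\sqrt{\bar u^2+u^2\tanh^2\sigma}$. Differentiation gives
\[
z'=\frac1G,\qquad y'=\frac{u(1-\tanh^2\sigma)}{G},\qquad z'-uy'=G .
\]
Hence $z=uy+\int_0^sG(\sigma)\,d\sigma$. This is the claimed bound for $t=(1+u)/2$, since $v(t)=\bar u$.
\end{proof}

\subsection{The uncertainty principle}

\begin{proof}[Proof of Theorem~\ref{thm:unc}]
We may assume that $p\ne0$ and $d<\delta k$. Take $a,\gamma$ from Lemma~\ref{lem:entropy}, and set
\[
s=\sqrt{\frac{\delta k-d}{7W^3}},\qquad
\Psi=sa+\frac{s^3\ln2}{3a},\qquad
\theta=s\gamma-\frac{s^3}{3a}.
\]
We have $s^2\le(1-\delta)/7\le a$ and $\gamma\ge1$, so $\theta>0$.

We first bound $\psi$. Let $\ell=a+\gamma h(t)$, which is at least $\max\{v(t),a\}$. We use $\tanh\sigma\le\sigma$, then $\sqrt{\ell^2+y}\le\ell+y/(2\ell)$, and then Pinsker's inequality $(1-2t)^2\le2(\ln2-h(t))$. This gives
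\[
\psi(t)\le s\ell+\frac{s^3(1-2t)^2}{6a}\le s\ell+\frac{s^3}{3a}\big(\ln2-h(t)\big)=\Psi+\theta h(t).
\]
For $m_+,m_->0$, concavity of the logarithm gives $t\ln m_++(1-t)\ln m_-+h(t)\le\ln(m_++m_-)$. Lemma~\ref{lem:F} now yields
\begin{equation}\label{eq:step}
F(m_+^\theta,m_-^\theta)\le e^\Psi(m_++m_-)^\theta .
\end{equation}
By continuity, this holds for all $m_+,m_-\ge0$.

Take the involutions from Lemma~\ref{lem:inv}. We claim that for $0\le j\le k$, every $g:\cube^j\to[-1,1]$ satisfies
\[
\|g(Z)\|_\op\le e^{j\Psi}\,|\mathrm{supp}\,g|^\theta .
\]
For $j=0$ the function $g$ is a scalar, and the claim is clear. For the inductive step, let $m_\pm=|\mathrm{supp}\,g_\pm|$. Apply Lemma~\ref{lem:split} with $\alpha_\pm=e^{(j-1)\Psi}m_\pm^\theta$, and then use homogeneity and~\eqref{eq:step}.

Now let $g=\operatorname{sign}(\chi p)$ on $B$ and $g=0$ elsewhere. Since $|B|\le e^{h(\rho)k}$, the claim and Lemma~\ref{lem:entropy} give
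\[
\ln\|g(Z)\|_\op\le k\big(\Psi+\theta h(\rho)\big)
=sk(1-\delta)+\frac{s^3k}{3a}\big(\ln2-h(\rho)\big)
\le sk(1-\delta)+\frac73s^3W^3 .
\]
By Lemma~\ref{lem:inv} and the choice of $s$,
\[
\frac{\sum_{x\in B}|p(x)|}{\sum_x|p(x)|}
\le\exp\Big(-s(\delta k-d)+\frac73s^3W^3\Big)
=\exp\Big(-\frac{2}{3\sqrt7}\Big(\frac{\delta k-d}{W}\Big)^{3/2}\Big).
\]
The theorem follows because $2/(3\sqrt7)>1/4$.
\end{proof}

\subsection{From the inequality to distributions}

\begin{lemma}\label{lem:dual}
Under the hypotheses of Theorem~\ref{thm:cons}, every $\epsilon:B\to\cube$ extends to a function $g$ on $\cube^k$ such that $|g|\le\eta$ outside $B$ and $\hat g(S)=0$ for $|S|\le d$.
\end{lemma}

\begin{proof}
Let $p$ have degree at most $d$. The factor in Theorem~\ref{thm:unc} is at most $\eta/(1+\eta)$, so
\[
\sum_{x\in B}|p(x)|\le\eta\sum_{x\notin B}|p(x)| .
\]
Hence $p|_{B^c}\mapsto-\sum_{x\in B}\epsilon(x)p(x)$ is a well-defined linear functional of norm at most $\eta$ on a subspace of $\ell_1(B^c)$. By the Hahn--Banach theorem, it equals $\sum_{x\notin B}g(x)p(x)$ for some $g:B^c\to[-\eta,\eta]$. Set $g=\epsilon$ on $B$. Then $\sum_xg(x)p(x)=0$ for all $p$ of degree at most $d$.
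\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
Apply Lemma~\ref{lem:dual} with $\epsilon\equiv1$, and let $Q=2^{-k}(1-g)$. This function is nonnegative, sums to one, and satisfies (i) and (ii). Its Fourier coefficients vanish for $1\le|S|\le d$. The last sentence of the theorem holds because $(4\ln2)^{2/3}<2$.
\end{proof}

\subsection{Moment comparison}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Assume that $b>1$, $p\ne0$ and $d\le k$. Let $c=2b-1$, and choose $s$ with $e^{2s}=c$. Then $\beta=(c-1)/(c+1)=1-1/b$, so $1/\beta$ is the exponent conjugate to $b$.

View a pair $w=(w_+,w_-)$ as the function $w_0+w_1x$ on $\cube$. Bonami's two-point inequalities~\cite[Chapter 9]{OD} state that, for $c\ge1$,
\[
w_0^2+w_1^2/c\le\|w\|_{1+1/c}^2,\qquad \|w\|_{1+c}^2\le w_0^2+cw_1^2 .
\]
Expanding the definitions gives $N_+(w)=2(1+\beta)(w_0^2+w_1^2/c)$ and $N_-(w)=2(1-\beta)(w_0^2+cw_1^2)$. Since $\frac{1}{1+1/c}=\beta+\frac1{1+c}$, H\"older's inequality yields
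\[
N_+(\alpha w)\le2(1+\beta)\|\alpha w\|_{1+1/c}^2
\le2(1+\beta)\|\alpha\|_{1/\beta}^2\|w\|_{1+c}^2
\le c\,\|\alpha\|_{1/\beta}^2\,N_-(w).
\]
Thus $F(\alpha)\le e^s\|\alpha\|_{1/\beta}$.

Take the involutions from Lemma~\ref{lem:inv}. Induction with Lemma~\ref{lem:split} gives $\|g(Z)\|_\op\le e^{sj}\|g\|_{1/\beta}$ for every $g$ on $\cube^j$. Lemma~\ref{lem:inv} then gives $|\E[g\chi p]|\le e^{sd}\|g\|_{1/\beta}\|p\|_1$ for every $g$ on $\cube^k$. Maximizing over $\|g\|_{1/\beta}=1$, we obtain $\|p\|_b\le c^{d/2}\|p\|_1$.
\end{proof}

\section{Statistical lower bound -- Proof of Theorem~\ref{thm:sq}}\label{app:sq}

\begin{proof}
Let $\E_\cU f^2=1$, and write $f(I,x)=\sum_S\hat f_I(S)\chi_S(x)$. Put $c_{I,S}=\E_{Q_I}\chi_S\in[-1,1]$. By uniformness,
\[
\E_{\cQ_\tau}f-\E_\cU f=\sum_{|S|\ge r}M_S(\tau),\qquad
M_S(\tau)=\E_I\big[c_{I,S}\,\hat f_I(S)\,\chi_S(\tau[I])\big].
\]
Since $\E_I\hat f_I(S)^2\le1$, we have $|M_S|\le1$. If $k\log_2q>n$, this already proves~\eqref{eq:sdn}. So assume that $k\log_2q\le n$.

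Let $\ell=|S|$. The function $M_S$ is a polynomial of degree at most $\ell$ in $\tau$. For each $\ell$-set $J\subseteq[n]$, the event $\{I[i]:i\in S\}=J$ has probability $\binom n\ell^{-1}$. Cauchy--Schwarz bounds $\hat M_S(J)^2$ by this probability times the expectation of $\hat f_I(S)^2$ restricted to the event. Summing over $J$ gives
\[
\|M_S\|_2^2\le\binom n\ell^{-1}\le(k/n)^\ell .
\]

Let $\cD'\subseteq\cD$ with $|\cD'|\ge|\cD|/q$. The map $\tau\mapsto\cQ_\tau$ is the orbit map of a group action, so its fibers have equal size. Hence $T=\{\tau:\cQ_\tau\in\cD'\}$ has density at least $1/q$, and a uniform $\tau\in T$ gives a uniform member of $\cD'$.

Put $b=1+\log_2q\ge2$. Hypercontractivity~\cite[Theorem 9.21]{OD} states that $\|M\|_b\le(b-1)^{\ell/2}\|M\|_2$ for $M$ of degree at most $\ell$. Therefore
\[
\E_{\tau\in T}|M_S(\tau)|\le q^{1/b}\|M_S\|_b\le2\Big(\frac{k\log_2q}{n}\Big)^{\ell/2}\le2\Big(\frac{k\log_2q}{n}\Big)^{r/2}.
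\]
Summing over at most $2^k$ sets $S$ completes the proof.
\end{proof}

\section{Worst-case geometries -- Proof of Theorems~\ref{thm:ball} and~\ref{thm:converse}}\label{app:worst}

We use the following observation.
\begin{quote}
$(\ast)$ If a polynomial of degree at most $D$ has negative mean and is nonnegative outside $B$, then $r(B)\le D$.
\end{quote}
Indeed, the polynomial has the same mean under every $D$-wise uniform distribution, so no such distribution avoids $B$.

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Write $v=1-\delta$, $u=1-2\rho$ and $X=\sum_ix_i$. Then $u^2=1-v^2<2\delta$. Let $B=\{x:X>uk\}=\{x:\wt(x)<\rho k\}$. The entropy bound for Hamming balls gives $1\le|B|\le2^{H(\rho)k}=L$.

By Lemma~\ref{lem:entropy}, $\delta k\ge\ln(2^k/L)\ge\ln2$, so $W>0.88$. Put
\[
\ell=\lceil3W\rceil\ge3,\qquad j=\lceil\delta k/2\rceil+\ell-2,\qquad D=2(j+\ell)+1 .
\]
Then $D<\delta k+12W+3\le\delta k+16W$. It suffices to show that $r(B)\le D$. This is trivial if $D\ge k$, so assume that $D<k$.

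The polynomials $K_i=\binom ki^{-1/2}\sum_{|S|=i}\chi_S$ are orthonormal. They satisfy $\E[XK_{i-1}K_i]=\sqrt{i(k-i+1)}$, and $\E[XK_iK_{i'}]=0$ when $|i-i'|\ne1$. For $j+2\le i\le j+\ell$ we have $0<k-2i\le vk-2\ell$, and hence
\[
4i(k-i+1)\ge k^2-(vk-2\ell)^2=u^2k^2+4\ell(vk-\ell)\ge u^2k^2+2\ell vk .
\]
Let $\varphi=\pi/(\ell+1)$ and $f=\sum_{i=1}^\ell\sin(i\varphi)K_{j+i}$. The coefficients are positive, and they form an eigenvector of the path on $\ell$ vertices with eigenvalue $2\cos\varphi$. Thus
\[
\E[Xf^2]\ge\sqrt{u^2k^2+2\ell vk}\,\cos\varphi\cdot\E f^2 .
\]
Since $\varphi\le\pi/4$, we have $\tan\varphi\le4/\ell$. Therefore
\[
u^2k^2\tan^2\varphi\le\frac{32\delta k^2}{\ell^2}=\frac{32W^3vk}{\ell^2}\le\frac{32}{27}\,\ell vk<2\ell vk .
\]
The last two displays give $\E[Xf^2]>uk\,\E f^2$. Now apply $(\ast)$ to $(uk-X)f^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
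No $r$-wise uniform distribution avoids $B$. So the origin lies outside the convex hull of the vectors $(\chi_S(x))_{1\le|S|\le r}$ with $x\notin B$. A separating hyperplane gives a polynomial of degree at most $r$ and mean zero that is at least $1$ outside $B$. Subtracting $1$, we obtain $p$ with $\E p=-1$ and $p\ge0$ outside $B$. Let $K=\max_S|\hat p(S)|$. There are finitely many sets $B$ for each $k$, so $K$ is bounded in terms of $k$.

Partition $[n]$ into blocks $V_1,\dots,V_k$, each of size at least $n/(2k)$. For $y\in B$, let $\sigma^y$ equal $-y_i$ on all of $V_i$, and put $\cA=\{\sigma^y:y\in B\}$. Let $G$ be the event that $I[i]\in V_i$ for all $i$. Then $\cU(G)\ge(2k)^{-k}$.

Suppose that the clauses of $\cQ$ are satisfied by $\sigma^y\tau$ for all $y\in B$. On the event $G$, this means that $x\,\tau[I]\notin B$. Consequently,
\begin{equation}\label{eq:gap}
\E_\cQ\big[1_G\,p(x\,\tau[I])\big]-\E_\cU\big[1_G\,p(x\,\tau[I])\big]\ge\cU(G)\ge(2k)^{-k}.
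\end{equation}
For $|S|\le r$ and $J\in\prod_{i\in S}V_i$, define
\[
\phi_{S,J}(I,x)=1_G\cdot1\{I[S]=J\}\cdot\chi_S(x),\qquad
\Delta_{S,J}=\E_\cQ\phi_{S,J}-\E_\cU\phi_{S,J}.
\]
There are at most $2^kn^r$ such pairs. The left side of~\eqref{eq:gap} equals $\sum_{S,J}\hat p(S)\Delta_{S,J}\prod_{j\in J}\tau[j]$. By Cauchy--Schwarz, the Euclidean norm of $\Delta$ satisfies
\[
|\Delta|\ge\Delta_0:=(2k)^{-k}K^{-1}2^{-k/2}n^{-r/2}.
\]

Let $f=2^{-k}\sum_{S,J}\epsilon_{S,J}\phi_{S,J}$, with independent uniform signs $\epsilon_{S,J}$. The law of $f$ does not depend on $\cQ$ or $\tau$. For each clause and each $S$, at most one $\phi_{S,J}$ is nonzero, so $|f|\le1$. The Rademacher sum $Y=\E_\cQ f-\E_\cU f$ has $\E Y^2=4^{-k}|\Delta|^2$ and $\E Y^4\le3(\E Y^2)^2$. The Paley--Zygmund inequality gives
\begin{equation}\label{eq:pz}
\Pr_\epsilon\big[\,|Y|\ge2^{-k-1}\Delta_0\big]\ge\frac3{16}.
\end{equation}

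Averaging~\eqref{eq:pz} over $\cQ\in\cD'$, we find signs for which $\E_{\cQ\sim\cD'}|\E_\cQ f-\E_\cU f|\ge\frac3{16}2^{-k-1}\Delta_0$. Since $0<\E_\cU f^2\le1$, this proves the bound on $\kappa_2$.

For the algorithm, draw six independent copies of $f$ and query $(1+f)/2$ for each. For large enough $C_k$, the oracle $\VSTAT(C_kn^r)$ determines each mean of $f$ with error less than $2^{-k-2}\Delta_0$. Answer ``planted'' if some estimate differs from $\E_\cU f$ by at least $2^{-k-2}\Delta_0$. This test never errs on $\cU$. By~\eqref{eq:pz}, it errs on a planted distribution with probability at most $(13/16)^6<1/3$.
\end{proof}

\section{Quiet planting of the optimal number of solutions -- Proof of Theorem~\ref{thm:main}}\label{app:main}

\paragraph{The estimate~\eqref{eq:main}.}
The upper bound is Theorem~\ref{thm:ball}. The lower bound is trivial if $\delta k-2W<0$. Otherwise, Theorem~\ref{thm:cons} with $\eta=1$ gives $r\ge\lfloor\delta k-2W\rfloor+1$.

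\paragraph{Items 1 and 2.}
For each $I$, the set $B_I=\{-\sigma[I]:\sigma\in\cA\}$ has at most $L$ points. By the definition of $r(k,L)$, some $(r-1)$-wise uniform distribution $Q_I$ avoids it. Let $\cQ$ draw $I$ uniformly and then draw $x\sim Q_I$. Every clause of $\cQ_\tau$ is satisfied by $\sigma\tau$ for all $\sigma\in\cA$. So the rotations of $\cQ$ plant $\cA$, and Theorem~\ref{thm:sq} gives item 1. Item 2 is Theorem~\ref{thm:converse}, applied to a set $B$ that attains the minimum in $r(k,L)$.

\paragraph{For $L\le k$, we have $k-r=O(\sqrt L)$.}
Let $L_0$ be a large absolute constant. The claim is trivial for $k\le L_0$. Since $r(k,L)$ is nonincreasing in $L$, we may assume that $L_0\le L\le k$.

Let $|B|\le L$. There is a set $J$ of $L$ coordinates on which the points of $B$ have distinct projections. Indeed, while two projections coincide, adding a coordinate that separates them increases the number of distinct projections.

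Let $\delta',\rho',W'$ be the parameters for $L$ points in dimension $L$, so that $h(\rho')=(\ln L)/L$. Then $1/(2L)\le\rho'\le1/L$. It follows that $1-\delta'=\Theta(L^{-1/2})$ and $W'=O(\sqrt L)$. Hence $d'=\lfloor\delta'L-2W'\rfloor$ equals $L-O(\sqrt L)$, and it is nonnegative for large $L_0$.

Lemma~\ref{lem:dual} with $\eta=1$ gives $g':\cube^J\to[-1,1]$ such that $\hat g'(S)=0$ for $|S|\le d'$ and $g'(y[J])=\chi_{[k]\setminus J}(y)$ for $y\in B$. The function $g(x)=g'(x[J])\chi_{[k]\setminus J}(x)$ equals $1$ on $B$ and is bounded by $1$ in absolute value. It has no Fourier coefficient of degree at most $d'+k-L$. So $2^{-k}(1-g)$ is a $(d'+k-L)$-wise uniform distribution that avoids $B$, and $k-r(B)\le L-d'=O(\sqrt L)$.

\paragraph{For $L\le k$, we have $k-r=\Omega(\sqrt L)$.}
Every $(k-1)$-wise uniform distribution meets the two-point set $\{x:x_2=\dots=x_k=1\}$. Thus $k-r\ge1$, and we may assume that $m=L-1$ is large. Let $B$ consist of the $L$ points $x$ with $\wt(x)\le1$ and $x_i=1$ for all $i>m$.

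For a small constant $c>0$, define $f$ on $\cube^m$ by $\hat f(S)=\max\{m-2|S|-c\sqrt m,\,0\}$. Its degree is less than $(m-c\sqrt m)/2$. By Parseval's identity,
\[
\E[\wt(x)f(x)^2]=\frac14\sum_{i=1}^m\sum_S\big(\hat f(S)-\hat f(S\triangle\{i\})\big)^2
\le m\,\big|\{S:m-2|S|>c\sqrt m-2\}\big| .
\]
Let $\zeta$ be a standard Gaussian. By the central limit theorem, with convergence of second moments, the ratio of the right side to $\E f^2=\sum_S\hat f(S)^2$ tends to $\Pr[\zeta>c]/\E\max\{\zeta-c,0\}^2$ as $m\to\infty$. This limit is continuous in $c$ and equals $1$ at $c=0$. Fix $c>0$ for which it is below $2$. For large $m$, the polynomial
\[
\big(\wt(x_1,\dots,x_m)-2\big)\,f(x_1,\dots,x_m)^2\prod_{i>m}(1+x_i)
\]
then has negative mean. It is nonnegative outside $B$, and its degree is at most $k-c\sqrt m+1$. By $(\ast)$, $k-r\ge c\sqrt m-1$. \qed

\end{document}
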